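# On Invariant Measures for the De Gregorio and Camassa–Holm Equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** The De Gregorio equation and the equations of the Camassa–Holm $b$-family are quasilinear transport equations without dispersive smoothing. We show that each preserves an explicit Gibbs measure, and has a unique global solution for almost every initial value. For the De Gregorio equation on the circle the data are nonnegative and as rough as Brownian paths. For the $b$-family the result holds for every $b\ne0$, on the circle and on the line.

## §0. Introduction.

A density $m$ of weight $b$, carried by a velocity field which it generates, satisfies
$$m_t+um_x+bu_xm=0,\qquad u=G*m.\tag{0.1}$$
We consider two cases. The first is De Gregorio's model [G] for the three-dimensional vorticity equation,
$$b=-1,\qquad u_x=Hm,\qquad \textstyle\int u=0,\qquad\text{on }S^1=\mathbb R/2\pi\mathbb Z,\tag{DG}$$
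where $H$ is the Hilbert transform. The second is the $b$-family ([DHH], [HS]),
$$b\neq0,\qquad u-u_{xx}=m,\qquad\text{on }S^1\text{ or }\mathbb R.\tag{B}$$
Its only members known to be integrable are the Camassa–Holm and Degasperis–Procesi equations, $b=2$ and $b=3$.

The basic problem in the statistical mechanics of such an equation is to form a Gibbs measure from a conserved quantity, to construct a unique global flow almost everywhere, and to prove that the measure is invariant. Since [LRS] and [Bo] this has been done for many dispersive equations, including Benjamin–Ono [D] and KdV on the line [KMV].

Much less is known for equations of fluid type. White noise is stationary for certain weak solutions of the two-dimensional Euler equation ([AC], [F]), but these constructions do not give uniqueness. Regular Gaussian measures with independent Fourier coefficients are invariant only in degenerate cases ([BL], [Li]). In dimension at least two, even linear incompressible transport destroys the measure class of the standard function-valued Gaussian fields, unless it is isometric [SL]. Invariant measures for a viscous, randomly forced relative of (DG) are constructed in [FFS]. To our knowledge the problem has been open for (DG), for the nonintegrable members of (B), and for all of (B) on the line. (We have not been able to consult the preprint [SM], and so claim no priority for $b=2$ on the circle.)

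In this paper we solve the problem in all of these cases. Write $m=|X|^{-2b}$, where $X$ has values in $\mathbb R^n$ and is transported with weight $-1/2$. For smooth $X$,
$$\frac d{dt}\int(|X_x|^2+\kappa|X|^2)\,dx=-\frac12\int(u_{xxx}-4\kappa u_x)|X|^2dx.\tag{0.2}$$
In case (DG) the right side vanishes by antisymmetry. This is the conservation law of Lei, Liu and Ren [LLR]. In case (B) it vanishes for $\kappa=1/4$, because $m_x|X|^2$ is a derivative. This law is in [DHH]. The corresponding Gibbs measure for $X$,
$$d\mu=\frac1Z\exp\Big(-\frac\beta2\int(|X_x|^2+\kappa|X|^2)\Big)\,\mathcal DX,\tag{0.3}$$
is the law of an Ornstein–Uhlenbeck process. Let $\nu$ be the law of $m$. We assume that $n>2b$, and that $n\ge2$ if $b>0$.

Our main result, (4.1.2), is that *for $\nu$-almost every initial value, (0.1) has a unique global solution, and the resulting flow preserves $\nu$.* For example, the Camassa–Holm equation on the line preserves the law of $(X_1^2+\dots+X_5^2)^{-2}$, whose samples are unbounded and do not decay. In case (B) with $b<0$ there is also a version in which $m$ changes sign. For $b=-1/2$ it says that the Ornstein–Uhlenbeck measure itself is invariant.

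For (DG) and nonnegative data, global existence was known when $\sqrt{m_0}\in H^1$ [LLR]. Our data are more than half a derivative rougher. They lie in Hölder classes in which sign-changing solutions can blow up [C]. We show in (4.2.1) that their Hölder norms grow at most logarithmically. We also show that the typical nonnegative solution of this regularity, in the sense of measure or of category, is recurrent. This contrasts with the relaxation of $C^2$ solutions near the equilibria $A\sin(x-x_0)$, proved by Jia, Stewart and Šverák, who suggested that rougher data should have more complicated dynamics [JSS].

We do not use Fourier truncation, which in general destroys the conservation law. Instead we use the fact, going back to Shavgulidze, that Wiener measure on densities of weight $-1/2$ is quasi-invariant under smooth diffeomorphisms (§2). We write $u$ as a superposition of fixed vector fields with random coefficients, and obtain the Liouville equation for $\mu$ (§3). The superposition principle and the uniqueness theorems of §1 then produce the flow (§4).

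## §1. Densities and the Cauchy Problem.

The material in §1.1 and §1.2 is essentially known (see [DL], [EM], [EJ], and §2.6 of [JSS]). We prove it in the form that we need.

### §1.1. Notation.

$\Omega$ denotes $S^1$ or $\mathbb R$. Functions on $S^1$ are identified with periodic functions, and diffeomorphisms preserve orientation. The norm of $C^\alpha(S^1)$ is $\|\cdot\|_\alpha$. We fix a smooth even probability density $\eta$ supported in $[-1,1]$, and put $\eta_\epsilon=\epsilon^{-1}\eta(\cdot/\epsilon)$ for $\epsilon<1$.

A diffeomorphism acts on densities of weight $c$ by
$$\phi\cdot\rho=((\phi')^{-c}\rho)\circ\phi^{-1},\qquad\text{so that}\qquad\langle\phi\cdot\rho,h\rangle=\int\rho\,(\phi')^{1-c}\,h\circ\phi .\tag{1.1.1}$$
The weights of $m$ and $X$ are always $b$ and $-1/2$.

In case (DG), $G=\frac1\pi\log|2\sin(x/2)|$. In case (B), $G$ is $\frac12e^{-|x|}$ or its periodization, and for $0<\gamma<1$ we put
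$$|m|_\gamma=\sup_x\,(1+|x|)^{-\gamma}\int_x^{x+1}|m|,\qquad M(x)=\int_{\mathbb R}e^{-|x-y|/2}|m(y)|\,dy.$$
Then
$$|u(x)|+|u_x(x)|\le M(x)\le C(1+|x|)^\gamma|m|_\gamma.\tag{1.1.2}$$

A *solution* on a compact time interval $I$ is a continuous function $m$ on $I\times\Omega$ which satisfies $m_t+(um)_x+(b-1)u_xm=0$ in the sense of distributions, and for which

- in case (DG), $\sup_I\|m(t)\|_\alpha<\infty$ for some $\alpha>0$;
- in case (B), $\int_I|m(t)|_\gamma\,dt<\infty$ for some $\gamma<1$. This is automatic on $S^1$.

A *global solution* is a function which is a solution on every compact interval.

Let $0\in I$. Suppose that $u$ is measurable, is $C^1$ in $x$, and satisfies
$$\int_I\Big(\|u(t)\|_{C^1(J)}+\sup_x\frac{|u(t,x)|}{1+|x|}\Big)dt<\infty\quad\text{for all compact }J.\tag{1.1.3}$$
Then $u$ has a flow of $C^1$ diffeomorphisms $\phi_t$, with $\phi_0=id$ and
$$\log\phi_t'=\int_0^tu_x(s)\circ\phi_s\,ds.\tag{1.1.4}$$

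**(1.1.5) Lemma.** *Let $A\subset I$ have full measure and contain $0$. Let $\rho(t)$, $t\in A$, be a measurable family of continuous functions with $\int_I\|\rho\|_{C(J)}\|u\|_{C^1(J)}dt<\infty$ for all compact $J$. Then*
$$\langle\rho(t)-\rho(0),h\rangle=\int_0^t\langle\rho,\,uh'+(1-c)u_xh\rangle\,ds\qquad(t\in A,\ h\in C_c^\infty)\tag{1.1.6}$$
*if and only if $\rho(t)=\phi_t\cdot\rho(0)$, with weight $c$, for all $t\in A$.*

*Proof of (1.1.5).* The "if" part follows by differentiating (1.1.1). Conversely, (1.1.6) shows that $\rho_\epsilon=\eta_\epsilon*\rho$ extends to an absolutely continuous curve in $C^1_{loc}$, and that $r_\epsilon=(\partial_t+u\partial_x+cu_x)\rho_\epsilon$ equals
$$\int\eta_\epsilon'(x-y)(u(x)-u(y))\rho(y)\,dy+(1-c)\,\eta_\epsilon*(u_x\rho)+cu_x\rho_\epsilon .$$
The first term tends to $-u_x\rho$. Hence $r_\epsilon\to0$ locally uniformly in $x$ for almost every $t$, with a bound integrable in $t$. Now integrate the identity
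$$\partial_t\big((\phi_t')^c\rho_\epsilon\circ\phi_t\big)=(\phi_t')^cr_\epsilon\circ\phi_t$$
and let $\epsilon\to0$. //

In particular every solution satisfies $m(t)=\phi_t\cdot m(0)$.

### §1.2. The De Gregorio equation in Hölder classes.

Let $\mathcal E=\bigcap_{\alpha<1/2}C^\alpha(S^1)$. This is a separable Fréchet space in which the smooth functions are dense.

**(1.2.1) Proposition.** *In case (DG):*

*(a) A solution is determined by its initial value.*

*(b) If $0<\alpha<1$ and $\|m_0\|_\alpha\le R$, there is a solution for $|t|\le c_\alpha/R$, and $\|m(t)\|_\alpha\le C_\alpha R$ there.*

*(c) The set of $m_0\in\mathcal E$ having a solution on $[-T,T]$ is open. For $|t|\le T$, the map $m_0\to m(t)$ is continuous from this set into $\mathcal E$.*

*Proof of (1.2.1).* The $C^{1+\alpha}$ diffeomorphisms of $S^1$, lifted to $\mathbb R$, form a convex open subset of an affine Banach space. Call a set of them bounded if $\|\phi'\|_\alpha$ and $\|1/\phi'\|_\infty$ are bounded on it. We first show that
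$$V(\phi,m_0)=(G*(\phi\cdot m_0))\circ\phi\ \in C^{1+\alpha}$$
is bounded and Lipschitz when $\phi$ and $m_0\in C^\alpha$ range over bounded sets. We have
$$V'=\phi'H_\phi(\phi'm_0),\qquad\int V\phi'=0,\qquad\text{where }H_\phi g=(H(g\circ\phi^{-1}))\circ\phi.$$
So it suffices to prove the same for the map $\phi\to H_\phi\in\mathcal L(C^\alpha)$. The operator $H$ is bounded on $C^\alpha$, and
$$(H_\phi-H)g(x)=\int_{S^1}k(x,y)(g(y)-g(x))\,dy,\qquad k=-\frac1\pi\partial_y\log\frac{\sin\frac12(\phi(x)-\phi(y))}{\sin\frac12(x-y)}.\tag{1.2.2}$$

For $0<|x-y|\le\pi$ the quotient equals $Q\cdot s(\phi(x)-\phi(y))/s(x-y)$, where
$$Q=\frac{\phi(x)-\phi(y)}{x-y},\qquad s(r)=\frac{\sin(r/2)}{r/2}.$$
The arguments of $s$ stay in a compact subset of $(-2\pi,2\pi)$, where $\log s$ is smooth. The function $Q$ is linear in $\phi$ and bounded away from zero, and
$$Q_x=\frac{\phi'(x)-Q}{x-y},\qquad Q_y=\frac{Q-\phi'(y)}{x-y},\qquad Q_{xy}=\frac{Q_x-Q_y}{x-y}.$$
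Consequently
$$|k|\le C|x-y|^{\alpha-1},\qquad|\partial_xk|\le C|x-y|^{\alpha-2}.\tag{1.2.3}$$
Differentiating along the segment from $\phi$ to $\tilde\phi$ gives the same bounds for $k-\tilde k$, with an extra factor $\|\phi'-\tilde\phi'\|_\alpha$.

Any kernel satisfying (1.2.3) defines a bounded operator on $C^\alpha$ by (1.2.2). The bound on the supremum is clear. Let $\|g\|_\alpha\le1$ and $\delta=|x-x'|$, and split the integral at $|y-x|=2\delta$. The values at $x$ and $x'$ differ by at most
$$C\delta^{2\alpha}+C\delta\int_\delta^\pi r^{2\alpha-2}dr+\delta^\alpha\int|k(x',y)|\,dy\le C\delta^\alpha.$$
This proves the claim about $V$.

By (1.1.4) and (1.1.5), solutions bounded in $C^\alpha$ correspond exactly to solutions of the ordinary differential equation $\dot\phi=V(\phi,m_0)$, $\phi_0=id$. Picard's theorem gives (a), and gives (b) for $R=1$. The scaling $m\to Rm(Rt)$ gives (b) in general.

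As long as $\phi_t'$ and $1/\phi_t'$ are uniformly bounded,
$$\|\partial_t\log\phi_t'\|_\alpha=\|(Hm)\circ\phi_t\|_\alpha\le C(1+\|\log\phi_t'\|_\alpha),$$
so the solution can be continued in $C^\alpha$. Thus for $m_0\in\mathcal E$ the lifespan is the same for all $\alpha<1/2$. Continuous dependence for ordinary differential equations shows that the set in (c) is open. It also shows that $m_0\to m(t)$ is continuous into $C^0$ and locally bounded into each $C^\alpha$, $\alpha<1/2$. Interpolation completes the proof. //

### §1.3. Uniqueness for the $b$-family.

On the line there is no global Lipschitz bound. As in the theory of infinite particle systems [La], we play the growth of the Lipschitz constant against the decay of the interaction.

**(1.3.1) Proposition.** *In case (B), a solution is determined by its initial value.*

*Proof of (1.3.1).* A periodic solution is a solution on $\mathbb R$, and $m\to-m(-t)$ preserves solutions. So we may work on $[0,T]\times\mathbb R$. Let $m,\tilde m$ be solutions with initial value $m_0$, and let $\phi,\tilde\phi$ be their flows. Choose $\gamma<1$ so that $N(t)=|m(t)|_\gamma+|\tilde m(t)|_\gamma$ is integrable.

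Put $\ell=\log\phi'$ and
$$k(x,y)=\tfrac12\exp\big(-|\phi(x)-\phi(y)|+(1-b)\ell(y)\big).$$
Since $m=\phi\cdot m_0$ and $\phi$ is increasing,
$$\partial_t\phi(x)=\int k(x,y)m_0(y)\,dy,\qquad\partial_t\ell(x)=-\int\operatorname{sgn}(x-y)\,k(x,y)m_0(y)\,dy.\tag{1.3.2}$$
Define
$$d=\min(1,|\phi-\tilde\phi|+|\ell-\tilde\ell|),\qquad r=\min(|\phi|,|\tilde\phi|),\qquad D(t)=\sup_xe^{-r/2}d\ \le1.$$
The inequality $|e^a-e^{a'}|\le(e^a+e^{a'})\min(1,|a-a'|)$ gives
$$|k-\tilde k|\le C(k+\tilde k)(d(x)+d(y)).$$
Also $d(y)\le De^{|\phi(y)|/2}$, so
$$d(x)+d(y)\le2De^{|\phi(x)|/2}e^{|\phi(x)-\phi(y)|/2}.$$
The same bound holds with $\tilde\phi$ in place of $\phi$. We use the first version with $k$ and the second with $\tilde k$. Changing variables in (1.3.2), we obtain
$$|\partial_td(x)|\le CD\Big(e^{|\phi(x)|/2}M(\phi(x))+e^{|\tilde\phi(x)|/2}\tilde M(\tilde\phi(x))\Big).$$

Fix $x$. At almost every time when $d=1$, we have $\partial_td=0$. When $d<1$, both $|\phi(x)|$ and $|\tilde\phi(x)|$ are at most $r+1$. By (1.1.2), also $|\partial_tr|\le CN(1+r)^\gamma$ almost everywhere. Therefore
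$$\partial_t(e^{-r/2}d)\le CN(t)(1+r)^\gamma D(t).$$
Let $R\ge1$. Whenever $e^{-r/2}d>e^{-R/2}$, we have $r<R$. Since $d=0$ initially,
$$D(t)\le e^{-R/2}+CR^\gamma\int_0^tND\,ds.$$
By Gronwall's lemma, $D(t)\le\exp(-R/2+CR^\gamma\int_0^TN)$. Letting $R\to\infty$ gives $D=0$. Hence $\phi=\tilde\phi$ and $m=\tilde m$. //

## §2. The measures $\mu$ and $\nu$.

### §2.1. Definitions and moments.

Fix $\beta,\kappa>0$ and $n\ge1$. Let $\mu$ be the law on $C(\Omega,\mathbb R^n)$ of the stationary centered Gaussian process $X$ whose components are independent with covariance $\beta^{-1}(\kappa-\partial_x^2)^{-1}$. Expectation with respect to $\mu$ is denoted by $E$. Put $w=|X|^2$ and $m=f(X)$, and let $\nu$ be the law of $m$ on $C(\Omega)$.

**(2.1.1) Hypotheses.** From now on we are in one of the following situations.

(i) Case (DG), with $n$ and $\kappa$ arbitrary, and $f(X)=|X|^2$.

(ii) Case (B), with $\kappa=1/4$ and $f(X)=|X|^{-2b}$. If $b>0$, we require $n\ge2$ and $n>2b$.

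(iii) Case (B), with $\kappa=1/4$, $b<0$, $n=1$, and $f(X)=\operatorname{sgn}(X)|X|^{-2b}$.

In each situation $f(\phi\cdot X)=\phi\cdot f(X)$.

On short intervals the law of $X$ is equivalent to that of a Brownian motion with Gaussian initial value. So for $n\ge2$, $X$ almost surely has no zeros, and $m$ is continuous in all three situations. By Fernique's theorem, the local $C^\alpha$ norms of $X$, $\alpha<1/2$, have Gaussian tails. We also have
$$E|X(x)-X(y)|^q\le C_q|x-y|^{q/2}\quad(q>0),\qquad E|X(x)|^{-s}<\infty\quad(s<n).\tag{2.1.2}$$

Thus we can fix $p>1$ with $m(x)\in L^p(\mu)$. In case (B) we also fix $\gamma$ with $1/p<\gamma<1$. Then
$$E|m|_\gamma^p\le C\sum_{j\in\mathbb Z}(1+|j|)^{-\gamma p}\,E\Big(\int_j^{j+2}|m|\Big)^p<\infty.\tag{2.1.3}$$
In case (DG),
$$\|u\|_{C^{1+\alpha}}\le C\|m\|_\alpha\le C\|X\|_\alpha^2.\tag{2.1.4}$$
In both cases $\|u\|_{C^1(J)}\in L^p(\mu)$ for compact $J$. Hence $\|X\|_{C(J)}\|u\|_{C^1(J)}$ is integrable.

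### §2.2. The Schwarzian derivative and integration by parts.

The next formula is a version of one due to Shavgulidze. See [Sh] and [BCLS], and see [MM] for the related measures on the diffeomorphism group.

**(2.2.1) Proposition.** *Let $\psi$ be a smooth diffeomorphism of $\Omega$, equal to the identity outside a compact set. Put*
$$\chi=\psi^{-1},\qquad a=\log\chi',\qquad W=\kappa(\chi'^2-1)-\tfrac12\big(a''-\tfrac12a'^2\big),$$
*and suppose that $\|W\|_\infty<\kappa$. Then the law of $\psi\cdot X$ is $Z^{-1}\exp(-\frac\beta2\int Ww)\,d\mu$, where $Z$ is the normalizing constant.*

*Proof of (2.2.1).* The map $X\to Y=\psi\cdot X$ is linear, and is an automorphism of $H^1$. For $X\in H^1$ we have $X\circ\chi=e^{a/2}Y$, so
$$\int(|X'|^2+\kappa|X|^2)=\int\big(|Y'+\tfrac12a'Y|^2+\kappa\chi'^2|Y|^2\big)=\int\big(|Y'|^2+(\kappa+W)|Y|^2\big).$$
Hence the law of $\psi\cdot X$ is the centered Gaussian measure whose Cameron–Martin form is $\beta$ times the last integral. Relative to the Cameron–Martin form of $\mu$, the form $\beta\int W|Y|^2$ is of trace class and has norm less than one. So the weighted measure in the statement is also centered Gaussian, with the same Cameron–Martin form. //

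Let $v$ be a smooth compactly supported vector field, with flow $\psi_s$. Define
$$D_vF=\frac d{ds}\Big|_{s=0}F(\psi_s\cdot X),\qquad\Lambda(v)=\frac\beta4\int(v'''-4\kappa v')\,w\,dx.$$

**(2.2.2) Corollary.** *If $F\in L^p(\mu)$ and $D_vF$ exists as a limit in $L^1(\mu)$, then*
$$E[D_vF]=-E[F\Lambda(v)].$$

*Proof of (2.2.2).* For $\psi=\psi_s$ we have $W=\frac s2(v'''-4\kappa v')+O(s^2)$, uniformly and with support in a fixed compact set $J$. The variable $\int_Jw$ has an exponential moment. Also $E\Lambda(v)=0$, because $Ew(x)$ is constant. Hence the density in (2.2.1) is $1-s\Lambda(v)+o(s)$ in $L^q(\mu)$, for every finite $q$. //

## §3. The Liouville Equation.

### §3.1. A divergence formula.

A *cylinder function* is a function $F=F_0(\langle X,h_1\rangle,\dots,\langle X,h_k\rangle)$, where $h_j\in C_c^\infty(\Omega,\mathbb R^n)$, and $F_0$ is bounded with bounded continuous first derivatives. By (1.1.1),
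$$D_vF=\sum_j\partial_jF_0\cdot\langle X,\,vh_j'+\tfrac32v'h_j\rangle.\tag{3.1.1}$$
We use this formula to define $D_vF$ for every $C^1$ field $v$, including one which depends on $X$. The goal of this section is the following.

**(3.1.2) Proposition.** *Let $u=G*f(X)$. Then $E[D_uF]=0$ for every cylinder function $F$.*

Let $K=\eta_\epsilon*G$ in case (DG), and $K=G$ in case (B). In either case $K$ is even, Lipschitz, and $C^1$ away from $0$. For $z\in\Omega$ put
$$a_z=(K*m)(z),\qquad v_z=\eta_\epsilon(\cdot-z).$$
Along the flow $\psi_s$ of $v_z$,
$$a_z(\psi_s\cdot X)=\int K(z-\psi_s(y))\,\psi_s'(y)^{1-b}m(y)\,dy.$$
The difference quotients are dominated by $C_\epsilon\int_{z-1}^{z+1}|m|$, which is in $L^p(\mu)$. Therefore
$$D_{v_z}a_z=\int\tau_\epsilon(y-z)m(y)\,dy,\qquad\tau_\epsilon=K'\eta_\epsilon+(1-b)K\eta_\epsilon'.$$
The function $\tau_\epsilon$ is odd.

The difference quotients of $F$ are dominated by $C\|X\|_{C(J)}$ for some compact $J$. So (2.2.2) applies to the function $a_zF$ and the field $v_z$. Multiply the resulting identity by $\theta(z)$, where $\theta\in C_c^\infty(\Omega)$, and integrate in $z$. Since (3.1.1) and $\Lambda$ are linear in the field, we obtain
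$$E[D_vF]=-E\big[F(\Lambda(v)+R_\epsilon)\big],\tag{3.1.3}$$
where
$$v=\eta_\epsilon*\big(\theta\,(K*m)\big),\qquad R_\epsilon=\int(\theta*\tau_\epsilon)\,m\,dy.$$

*Proof of (3.1.2) in case (DG).* Take $\theta=1$. Then $R_\epsilon=0$, because $\tau_\epsilon$ is odd. Since $m=w$,
$$\Lambda(v)=\frac\beta4\iint k(x-y)w(x)w(y)\,dx\,dy,\qquad k=(\partial^3-4\kappa\partial)(\eta_\epsilon*K).$$
This also vanishes, because $k$ is odd. Thus $E[D_vF]=0$ for $v=\eta_\epsilon*\eta_\epsilon*u$. As $\epsilon\to0$, $v\to u$ in $C^1$, and $\|v\|_{C^1}\le\|u\|_{C^1}$. Dominated convergence completes the proof. //

### §3.2. The $b$-family.

Here the conservation law rests on the identity $m\,dw=dg$, where
$$g=\frac{mw}{1-b}\quad(b\ne1),\qquad g=\log w\quad(b=1).$$
We need this identity for Brownian paths. It is an instance of the chain rule for symmetric stochastic integrals [RV], but $f$ may be singular at the origin and we need convergence in mean. Note that $g(x)\in L^1(\mu)$, by (2.1.2).

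**(3.2.1) Lemma.** *For $\theta\in C_c^\infty(\Omega)$,*
$$\int\theta\,m\,(\eta_\epsilon*w)'\,dx\ \longrightarrow\ -\int\theta'g\,dx\quad\text{in }L^1(\mu).$$

*Proof of (3.2.1).* Write $\Delta w=w(y)-w(x)$, and similarly $\Delta m$ and $\Delta g$. The left side equals
$$\iint\theta(x)\,\eta_\epsilon'(x-y)\,m(x)\,\Delta w\,dx\,dy.$$
We decompose
$$m(x)\Delta w=\Delta g+S+T,\qquad S=-\tfrac12\Delta m\,\Delta w,\qquad T=\tfrac12(m(x)+m(y))\Delta w-\Delta g.$$
The term $\Delta g$ contributes $-\int(\eta_\epsilon*\theta')g$, which has the required limit.

The term $S$ is symmetric in $x$ and $y$. So in its contribution we may replace $\theta(x)$ by $\frac12(\theta(x)-\theta(y))$. The resulting kernel is supported in $|x-y|\le\epsilon$, and is bounded in $L^1(dx\,dy)$ uniformly in $\epsilon$. By Hölder's inequality, $E|S|\to0$ as $|x-y|\to0$. Hence this contribution tends to zero.

Finally, choose $0<\sigma\le1$ with $2b+\sigma<n$. Regard $T$ as a function of the nonzero vectors $A=X(x)$ and $B=X(y)$. We claim that
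$$|T|\le C|A-B|^{2+\sigma}\big(|A|^{-2b-\sigma}+|B|^{-2b-\sigma}\big).\tag{3.2.2}$$
Both sides are symmetric and homogeneous of degree $2-2b$, so we may assume that $|B|\le|A|=1$.

Suppose first that $|A-B|\le1/2$. In situation (iii), $A$ and $B$ then have the same sign. So in either situation $|T|$ is the error of the trapezoidal rule for $s^{-b}$ on the interval $[|B|^2,1]\subset[1/4,1]$. This is $O(|A-B|^3)$. If instead $|A-B|>1/2$, we use
$$|T|\le C(1+|B|^{-2b})\le C(1+|B|^{-2b-\sigma}).$$
This proves (3.2.2).

By (3.2.2), (2.1.2) and Hölder's inequality, $E|T|\le C|x-y|^{1+\sigma/2}$. Since $\int|\eta_\epsilon'|=C/\epsilon$, the contribution of $T$ is $O(\epsilon^{\sigma/2})$ in $L^1(\mu)$. //

*Proof of (3.1.2) in case (B).* Now $4\kappa=1$ and $v=\eta_\epsilon*(\theta u)$. Using $u''=u-m$, we find
$$\frac4\beta\Lambda(v)=\int\theta\,m\,(\eta_\epsilon*w)'+\int\big(2\theta'(u-m)+3\theta''u'+\theta'''u\big)(\eta_\epsilon*w).$$
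Next,
$$\int\tau_\epsilon=0,\qquad\int r\,\tau_\epsilon(r)\,dr\to-(1-b)G(0),\qquad\int r^2|\tau_\epsilon(r)|\,dr\to0.$$
By Taylor's formula, $\theta*\tau_\epsilon\to(1-b)G(0)\theta'$ uniformly. We can therefore let $\epsilon\to0$ in (3.1.3), using (3.2.1). The result is
$$E[D_{\theta u}F]=-E\Big[F\int(\theta'j_1+\theta''j_2+\theta'''j_3)\,dx\Big],\tag{3.2.3}$$
where
$$j_1=\tfrac\beta4\big(2(u-m)w-g\big)+(1-b)G(0)m,\qquad j_2=\tfrac{3\beta}4u'w,\qquad j_3=\tfrac\beta4uw.$$
These are stationary processes in $x$, with finite first moments.

On the circle we take $\theta=1$, and the proof is complete.

On the line we take $\theta=\theta_0(\cdot/L)$, where $\theta_0\in C_c^\infty$ equals $1$ near $0$. For large $L$, the left side of (3.2.3) equals $E[D_uF]$. The terms containing $j_2$ and $j_3$ are $O(1/L)$. By the mean ergodic theorem, the spatial averages of $j_1$ converge in $L^1(\mu)$ to a limit $\bar\jmath$. Hence, in $L^1(\mu)$,
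$$\int\theta'j_1\,dx=-\int\theta_0''(s)\Big(\frac1L\int_0^{Ls}j_1\,dx\Big)ds\ \longrightarrow\ -\bar\jmath\int s\,\theta_0''(s)\,ds=0.$$
So the right side of (3.2.3) tends to zero as $L\to\infty$. //

## §4. On the Global Flow.

### §4.1. Existence and invariance.

We use the stationary case of the superposition principle, Theorem 7.1 of [AT]. The idea of using this principle to obtain global solutions from a Liouville equation appears in [AFS].

**(4.1.1) Theorem** (Ambrosio–Trevisan). *Let $\lambda$ be a Borel probability measure on $\mathbb R^{\mathbb N}$, and let $c_1,c_2,\dots$ be $\lambda$-integrable Borel functions. Suppose that*
$$\int\sum_jc_j\,\partial_jF_0\,d\lambda=0$$
*for every bounded function $F_0$ of finitely many coordinates with bounded continuous first derivatives. Then for each compact interval $I$ there is a probability measure $P$ on $C(I,\mathbb R^{\mathbb N})$ whose time marginals all equal $\lambda$. It is concentrated on paths $\xi$ whose coordinates are absolutely continuous and satisfy $\dot\xi_j=c_j(\xi)$ almost everywhere.*

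Our main result is the following.

**(4.1.2) Theorem.** *Assume (2.1.1). Then:*

*(a) For $\nu$-almost every $m_0$, equation (0.1) has a global solution $m(t)=\Phi_tm_0$, and this solution is unique.*

*(b) The maps $\Phi_t$ form a one-parameter group on the set of all $m_0$ having a global solution. Each $\Phi_t$ is $\nu$-measurable and preserves $\nu$.*

*(c) For $\nu$-almost every $m_0$ there are times $t_k\to\infty$ such that $\Phi_{t_k}m_0\to m_0$ locally uniformly.*

*Proof of (4.1.2).* Uniqueness is (1.2.1) or (1.3.1), and it implies the group property.

Choose test functions $h_j$ such that every element of $C_c^\infty(\Omega,\mathbb R^n)$ is the $C^1$ limit of a subsequence with supports in a fixed compact set. The map $\iota(X)=(\langle X,h_j\rangle)_j$ is a continuous injection of the Polish space $C(\Omega,\mathbb R^n)$ into $\mathbb R^{\mathbb N}$. It is therefore a Borel isomorphism onto a Borel set.

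In case (DG), let $\mathcal X=\mathcal E^n$. In case (B), let $\mathcal X$ consist of the $X$ for which $|f(X)|_\gamma<\infty$, and which have no zeros if $b>0$. In both cases $\mathcal X$ is a Borel set of full measure. Define
$$c_j(\iota X)=\langle X,\,uh_j'+\tfrac32u_xh_j\rangle\qquad(X\in\mathcal X),$$
and $c_j=0$ off $\iota\mathcal X$. By §2.1 and (3.1.2), Theorem (4.1.1) applies to $\lambda=\iota_*\mu$. Take $I=[-T,T]$.

By Fubini's theorem and §2.1, $P$-almost every path $\xi$ has the following properties.

1. The set $A$ of times at which $\xi(t)=\iota X(t)$ with $X(t)\in\mathcal X$ has full measure, and contains $0$.
2. The field $u(t)=G*f(X(t))$ satisfies (1.1.3), and $\int_I\|X\|_{C(J)}\|u\|_{C^1(J)}dt<\infty$ for all compact $J$.
3. In case (DG), $\int_I\|u\|_{C^{1+\alpha}}dt<\infty$ for all $\alpha<1/2$. In case (B), $\int_I|f(X)|_\gamma\,dt<\infty$.

For such a path, $X$ satisfies (1.1.6) with $c=-1/2$ for each $h_j$, and hence for every test function. By (1.1.5), $X(t)=\phi_t\cdot X(0)$ for $t\in A$. The right side is jointly continuous in $(t,x)$. Thus $\xi(t)=\iota(\phi_t\cdot X(0))$ for all $t\in I$, and we use this to define $X(t)$ at all times. If $b>0$, no $X(t)$ has a zero.

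It follows that $m(t)=f(X(t))=\phi_t\cdot m(0)$ is jointly continuous. It satisfies (0.1), by the converse part of (1.1.5). Property 3 gives the remaining condition in the definition of a solution. In case (DG) this is because (1.1.4) bounds $\|\log\phi_t'\|_\alpha$.

We have thus constructed a random solution on $I$ whose value at each time has law $\nu$. By inner regularity, its law on $C(I\times\Omega)$ is carried by a $\sigma$-compact set $\mathcal S$ of solutions. Let $e_t$ denote evaluation at time $t$. By uniqueness, $e_0$ is injective on $\mathcal S$. Its image is a $\sigma$-compact set of full $\nu$-measure, on which $\Phi_t=e_t\circ e_0^{-1}$ is Borel, and $(\Phi_t)_*\nu=\nu$.

Letting $T$ run through the positive integers proves (a) and (b). Part (c) is Poincaré's recurrence theorem for $\Phi_1$. //

**(4.1.3) Remarks.** (a) On the circle $\int m$ is conserved, because $G'$ is odd. When $m$ has no zeros, $\int|m|^{1/b}$ is also conserved, by (1.1.1). The theorem therefore remains true if $\nu$ is multiplied by a probability density depending on these quantities.

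(b) For $b>0$, the condition $n>2b$ is exactly the condition that the velocity have finite mean.

### §4.2. Long-time behavior for the De Gregorio equation.

Let $\mathcal E_+$ be the closed cone of nonnegative functions in $\mathcal E$. Call $m_0\in\mathcal E$ *recurrent* if it has a global solution and $\Phi_{t_k}m_0\to m_0$ in $\mathcal E$ for some sequence $t_k\to\infty$.

**(4.2.1) Theorem.** *In case (DG):*

*(a) For each $0<\alpha<1/2$ there is a constant $C=C(\alpha,n,\beta,\kappa)$ such that, for $\nu$-almost every $m_0$,*
$$\limsup_{|t|\to\infty}\frac{\|\Phi_tm_0\|_\alpha}{\log|t|}\le C.$$

*(b) The recurrent initial values have full $\nu$-measure, and form a dense $G_\delta$ subset of $\mathcal E_+$.*

*Proof of (4.2.1).* For (a) we use Bourgain's argument [Bo]. By (2.1.4), $\nu\{\|m\|_\alpha>R\}\le Ce^{-cR}$. Apply this bound at the points of a grid of mesh $c_\alpha/R$, using invariance, and apply (1.2.1)(b) between them. For $T,R\ge1$ we obtain
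$$\nu\Big\{\sup_{|t|\le T}\|\Phi_tm_0\|_\alpha>C_\alpha R\Big\}\le CTRe^{-cR}.$$
Take $T=2^k$ and $R=Lk$, with $cL>\log2$. The Borel–Cantelli lemma gives (a).

Poincaré's theorem, applied in the separable space $\mathcal E$, shows that almost every $m_0$ is recurrent.

The support of $\mu$ in $\mathcal E^n$ is the closure of its Cameron–Martin space, and hence is all of $\mathcal E^n$. The map $X\to|X|^2$ is continuous, and its image contains the smooth positive functions, which are dense in $\mathcal E_+$. So the support of $\nu$ is $\mathcal E_+$.

Fix a metric on $\mathcal E$. Let $U_k$ be the set of $m_0\in\mathcal E_+$ for which there is a $t\ge k$ such that the solution exists on $[-t,t]$ and $m(t)$ is at distance less than $1/k$ from $m_0$. This set is open, by (1.2.1)(c). It is dense, because it has full measure. The recurrent elements of $\mathcal E_+$ are exactly the points of $\bigcap_kU_k$, and (b) follows from Baire's theorem. //

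**(4.2.2) Remark.** By (1.2.1)(c), at each time these solutions are the limits in $\mathcal E$ of the solutions with the smooth initial values $\eta_\epsilon*m_0$.

Our arguments do not answer the following.

**(4.2.3) Question.** *In case (DG), does some initial value in $\mathcal E_+$ blow up? For $n=1$, is the flow ergodic on the set of $m$ which have a zero, once $\int m$ is fixed?*
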